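\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ep}{\varepsilon}
\newcommand{\wC}{\widetilde C}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The generic component of the moduli space of a plane curve germ\\
is a rational quasi-projective variety.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix any topological class of germs of reduced plane curves, with numbered branches. The
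generic component of its moduli space consists of the analytic classes of all the curves
whose Tjurina number is minimal. We prove that it is a quasi-projective variety with abelian
quotient singularities, and that this variety is rational. In particular, finitely many
rational invariants classify all these curves, and not only those of a smaller open set. For
other values of the Tjurina number, the quotient is known not to be separated in general. The
proof rests on a characterization of the curves with minimal Tjurina number by the splitting
type of a bundle of logarithmic vector fields on the first exceptional
divisor.\footnote{\textbf{Keywords}: moduli of curves, Tjurina number, logarithmic vector
fields, unipotent quotients. \textbf{A.M.S. class.}: 14H20, 32S15, 32S65, 14L30.}
\end{abstract}

\section*{Introduction}

Let $C$ be a germ of reduced curve in $(\C^2,0)$, with equation $f$ and with numbered
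branches. Its topological class $\TT$ is determined by the characteristic exponents of the
branches and their mutual intersection numbers. We write $C\sim C'$ if a germ of
biholomorphism sends each branch of $C$ to the branch of $C'$ with the same number. The
Zariski problem \cite{Z} asks for the structure of the marked moduli space $\TT/\!\sim$.

Up to an additive constant, the codimension in $\TT$ of the orbit of $C$ is the Tjurina number
$$\tau(C)=\dim \C\{x,y\}/(f,f_x,f_y).$$
We call $C$ \emph{$\tau$-minimal} if $\tau(C)$ is the smallest value taken on $\TT$. These
curves form the open set $\TT_{\min}$ of the orbits of maximal dimension, and
$$M=\TT_{\min}/\!\sim$$
is the \emph{generic component} of the moduli space. No larger invariant open set can have a
geometric quotient. The question whether $M$ is an algebraic variety goes back to the study of
the generic component in Chapter VI of \cite{Z} and in Teissier's appendix to that book.

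A theorem of Rosenlicht makes some dense open subset of $M$ a variety, without saying which
one. For smooth transverse branches, Genzmer and Paul \cite{GP} computed rational first
integrals on such an open set. They proposed to extend their approach to the other
topological classes, and did so for the topologically quasi-homogeneous ones \cite{GP2}.
Since then, two parts of the problem have been solved in general.

The dimension of $M$, first obtained for special classes in \cite{Z,De,Gr,BGM}, was found by
Genzmer for branches \cite{G1} and then for all curves \cite{G3,G4}; see also
\cite{AABM,FR}. Normal forms were given by Hefez, Hernandes and Rodrigues Hernandes
\cite{HH,HR} on each stratum where the set of values of the K\"ahler differentials is fixed.
However, $M$ may contain several of these strata, as the branches $(t^5,t^6+t^8)$ and
$(t^5,t^6+t^9)$ show, and the normal forms do not tell how the strata fit together.

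The difficulty is a real one. Already for semi-quasi-homogeneous singularities, the orbit
space with a fixed Tjurina number is in general not separated \cite{LP,GHP}. For this reason
Greuel, Hertling and Pfister \cite{GHP} fix a whole Hilbert function. To our knowledge, $M$
has been given a structure of variety only for deformations of quasi-homogeneous curves
\cite{LMP,LP} and for some particular classes, such as those of \cite{Z,LuP}.

\bigskip
{\bf Statements of the results.} The main result answers the question in every topological
class (theorem \ref{main}).

\bigskip
\textbf{Theorem.} \textit{The generic component $M$ is an irreducible quasi-projective variety
with abelian quotient singularities, and $\TT_{\min}\to M$ is a geometric quotient. Moreover,
$M$ is rational.}
\bigskip

\noindent Hence there is a morphism $I$ from $\TT_{\min}$ to a projective space such that
$C\sim C'$ if and only if $I(C)=I(C')$. For instance, if two holomorphic families $C_u$,
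$C'_u$ in $\TT_{\min}$ satisfy $C_u\sim C'_u$ for $u\neq0$, then $C_0\sim C'_0$. Forgetting
the numbering divides $M$ by a finite group, so the unmarked generic component is a
unirational quasi-projective variety with quotient singularities.

The first step is to recognize the $\tau$-minimal curves. Blow up the origin, and let $F$ be
the exceptional divisor, $C^0$ the strict transform of $C$, and $C^1=C^0\cup F$. A bundle
$\OO(a)\oplus\OO(b)$ on $F$ is \emph{balanced} if $|a-b|\leq1$. We prove (theorem
\ref{criterion}):

\bigskip
\textbf{Theorem.} \textit{For each class $\TT$ of singular curves there is $\ep\in\{0,1\}$
such that $C\in\TT$ is $\tau$-minimal if and only if the germs of $C^\ep$ are $\tau$-minimal
and the bundle of vector fields tangent to $C^\ep$ is balanced on $F$.}
\bigskip

\noindent The choice between $C^0$ and $C^1$ is modelled on the dicritical and invariant
components in Genzmer's algorithm \cite{G3,G4}, and the resulting value of the minimal Tjurina
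number is not new. What we need is that the criterion holds at every point of $\TT_{\min}$.

The criterion lets us construct the quotient by the biholomorphisms tangent to the identity,
by induction on the resolution. This quotient is quasi-affine (theorem \ref{unipotent}).
Section 2 gives the tool for the construction, and section 3 classifies the possible positions
of $F$ with respect to a germ of $C^\ep$. Section 4 glues these data along $F$. Section 5
deals with the remaining torus and with rationality, and ends with examples.

\bigskip
{\bf Conventions.} We denote by $\mm$ the maximal ideal, by $\Theta$ the module of germs of
vector fields, and by $\Der(C)$ the submodule of those tangent to $C$. It is free of rank two,
and the determinant of a basis is an equation of $C$ \cite{S2}. A germ has \emph{normal
crossings} if it is empty, smooth or a node. All inductions on curves are on the number of
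blowing-ups in the minimal embedded resolution.

By finite determinacy, formal and convergent germs give the same classification. Every orbit
considered below contains all the perturbations of its points of sufficiently high order. So
spaces and groups of germs are tacitly replaced by their jets of high order. We use two
standard facts on equisingular families (see \cite{W1,KP}).
\begin{itemize}
\item[(T1)] $\TT$ is smooth and irreducible. The infinitely near points of the resolution are
chosen one after the other on projective lines, and the equations form an open set in a vector
bundle over the variety of these choices. If one, two or three tangents are fixed, that
variety is open in an affine space, and the corresponding subvariety of $\TT$ has trivial
divisor class group.
\item[(T2)] A curve of $\TT$ amounts to distinct points $p_i\in F$ and germs $\wC_i$ at these
points such that the $\wC_i\cup F$ lie in prescribed topological classes. The same holds for
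families. Every analytic type in the class of $\wC_i$, or of $\wC_i\cup F$, occurs in this
way.
\end{itemize}

\section{The curves with minimal Tjurina number.}

Let $C$ be a singular curve of multiplicity $m$. Its strict transform $\wC=C^0$ meets $F$ at
points $p_1,\dots,p_n$. Near a point of $F$ we use coordinates $(x,t)$ with $F=\{x=0\}$, and
$x^j$ also stands for the $j$-th power of the ideal of $F$.

Let $T_0$ be the tangent sheaf of the blown-up surface and $T_1$ the sheaf of fields tangent
to $F$. Let $E_\ep\subset T_\ep$ be the sheaf of fields tangent to $C^\ep$. It is locally
free, and $E_\ep\cap x^jT_\ep=x^jE_\ep$. We have $x^jE_\ep/x^{j+1}E_\ep=E_\ep|_F(j)$, and
$E_\ep|_F$ has degree $-d$, where
$$d=m-1-\ep .$$
We put $k=\lfloor d/2\rfloor$ and $k'=\lceil d/2\rceil$. For $j\geq0$ we have
$$H^0(E_\ep)=\Der(C),\quad H^0(T_\ep)=\mm\Theta,\quad H^0(x^jT_1)=\mm^{j+1}\Theta,\quad
H^1(x^jT_\ep)=0 .$$
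The result of this section is the following.

\begin{theorem}\label{criterion}
For each class $\TT$ of singular curves there is $\ep\in\{0,1\}$ such that $C\in\TT$ is
$\tau$-minimal if and only if the germs of $C^\ep$ at the $p_i$ are $\tau$-minimal and
$E_\ep|_F$ is balanced. One can choose $\ep$ so that $\ep=0$ only occurs when $n\geq4$.
\end{theorem}

If $E=E_\ep$ is balanced on $F$, then $H^0(E|_F(j))=0$ for $j<k$ and $H^1(x^jE)=0$ for
$j\geq k$. Therefore:
\begin{equation}\label{bal}
\begin{array}{l}
H^0(E)=H^0(x^kE),\qquad H^0(E)\to H^0(E/x^jE)\ \text{ is onto for every } j,\\[2pt]
x^jE\ \text{ is generated by its global sections for } j\geq k'.
\end{array}
\end{equation}

\begin{lemma}\label{formula}
Let $\tau(C^\ep)$ be the sum of the Tjurina numbers of $C^\ep$ at the $p_i$. Then
$$\tau(C)=\tau(C^\ep)+\frac{m(m+1)}2-2-\ep m+h^1(E_\ep).$$
Moreover $h^1(E_\ep)\geq k(d-k-1)$, with equality if and only if $E_\ep|_F$ is balanced.
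\end{lemma}

\begin{proof}
Write $f=x^m\tilde f$. The map $\delta\mapsto\delta(f)$ identifies $T_\ep/E_\ep$ with
$x^mJ'$, where $J'=(x^\ep\tilde f_x,\tilde f_t)\subset\OO_{\wC}$. The colength of $J'$ is
$\tau(C^\ep)-\ep m$. For $\ep=1$ this holds because the Tjurina ideal $I$ of $x\tilde f$
satisfies $(I:x)=(\tilde f,x\tilde f_x,\tilde f_t)$ and $I+(x)=(x,\tilde f)$.

Let $J=(f_x,f_y)\subset\OO_C$. The cohomology sequence gives $H^1(E_\ep)=x^mJ'/\mm J$. Since
$\Der(C)\subset\mm\Theta$, the ideal $\mm J$ has colength $\tau(C)+2$ in $\OO_C$. Also
$\OO_C$ has colength $m(m-1)/2$ in $\OO_{\wC}$, and $x^mJ'$ has colength $m^2$ in $J'$. The
formula follows.

Next,
$$h^1(E_\ep)\geq h^1(E_\ep/x^kE_\ep)=h^0(E_\ep/x^kE_\ep)+\sum_{j=0}^{k-1}(d-2-2j),$$
and the last sum is $k(d-k-1)$. Equality holds in the balanced case. Conversely, assume
$h^1(E_\ep)=k(d-k-1)$. If $k\geq1$ we get $H^0(E_\ep|_F(k-1))=0$, and if $d=1$ we get
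$H^1(E_\ep|_F)=0$. In both cases $E_\ep|_F$ is balanced. If $d=0$, then $m=2$ and $\ep=1$. A
basis of $\Der(C)$ then has determinant
$f\partial_x\wedge\partial_y=x\tilde f\partial_x\wedge\partial_t$, so $E_1$ is always
trivial.
\end{proof}

For a generic curve the next bound is due to Genzmer \cite{G2}. We need it for all
$\tau$-minimal curves, and we prove it on the surface $z^2=f$. The link between Tjurina
numbers and $1$-forms on surface singularities goes back to Wahl \cite{W2}.

\begin{lemma}\label{order}
Let $C$ be singular and $\tau$-minimal. If $\delta\in\Der(C)$ has order $\nu$ and its initial
part is not a multiple of the radial field, then $m\leq2\nu+1$.
\end{lemma}

\begin{proof}
We may assume that $C$ is not a node and that $f$ and $\delta$ converge. Let $Y$ be the
minimal embedded resolution, $Z$ its exceptional divisor, $\Delta$ the reduced total transform
and $\Theta_Y=T_Y(-\log\Delta)$. The space $H^1(\Theta_Y)$ is tangent to the smooth base of
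the semi-universal equisingular deformation of $C$ \cite{W1,Ma}. As $\tau$ is constant on this
base, the Tjurina algebra is flat over it. So $\delta$ extends to a relative vector field
tangent to the family, and this field lifts to the simultaneous resolution. Hence the Lie
derivative $L_\delta$ acts by zero on $H^1(\Theta_Y)$.

By duality, $L_\delta$ acts by zero on $H^1_Z(\mathcal K)$, where
$\mathcal K=\Omega^1_Y(\log\Delta)\otimes\Omega_Y^2$. It therefore sends
$H^0(Y\setminus Z,\mathcal K)$ into $H^0(Y,\mathcal K)$. We apply this to
$\eta=f^{-1}i_\delta\omega\otimes\omega$, where $\omega=dx\wedge dy$. We have
$L_\delta\eta=2h\eta$ with $h=\operatorname{div}\delta-\delta(f)/2f$. Thus
$h\eta\in H^0(Y,\mathcal K)$.

Let $\Sigma$ be the normal surface $z^2=f$. The field $\delta$ lifts to it, and
$\alpha=i_\delta(\omega/z)$ is a holomorphic $1$-form on $\Sigma\setminus\{0\}$. We have
$d\alpha=h\omega/z$, so that $\alpha\otimes d\alpha=h\eta$. Take a resolution
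$\widetilde\Sigma$ which maps to $Y$ and on which the preimage of $\Delta$ has normal
crossings. Along an exceptional curve of $\widetilde\Sigma$, measure orders in a basis of
logarithmic forms. The order of $\alpha\otimes d\alpha$ is positive, and the order of
$d\alpha$ is at least that of $\alpha$. So $d\alpha$ has positive order, and it is holomorphic
on $\widetilde\Sigma$.

We now use a theorem of van Straten and Steenbrink \cite[Cor.~1.4]{SS}: a holomorphic $1$-form
on a punctured normal surface germ is holomorphic on a good resolution as soon as its
differential has at most simple poles there. Thus $\alpha$ is holomorphic on
$\widetilde\Sigma$. Above a general point of $F$,
$$\alpha=x^{\nu+1-m/2}\Bigl(g(x,t)\frac{dx}x+g_1(x,t)\,dt\Bigr),$$
and $g(0,t)\not\equiv0$ because the initial part of $\delta$ is not radial. Hence
$\nu+1-m/2>0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{criterion}]
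By lemma \ref{formula}, the first assertion holds for $\ep$ as soon as one curve of $\TT$
satisfies the two conditions. By (T1) and (T2) there is a curve $C$ such that $C$ and all the
germs of $C^0$ and $C^1$ are $\tau$-minimal.

The exact sequences
$$0\to\OO_F\,x\partial_x\to T_1|_F\to T_F\to0,\qquad 0\to T_F\to T_0|_F\to\OO(-1)\to0$$
induce exact sequences
\begin{equation}\label{ext}
\begin{array}{c}
0\to\OO(-a)\to E_1|_F\to\OO(2-b)\to0,\\[2pt]
0\to\OO(2-b)\to E_0|_F\to\OO(-1-a)\to0,
\end{array}
\end{equation}
with $a+b=m$. In both, $\OO(2-b)=T_F(-\sum b_ip_i)$ is the sheaf of restrictions to $F$ of the
fields tangent to $\wC$ and to $F$. Each $b_i$ is at least $1$.

We modify $C$ by replacing $\wC_i$ with its image under $(x,t)\mapsto(x,t+x\beta_i(t))$ if
$\ep=0$, or under $(x,t)\mapsto(u_i(t)x,t)$ if $\ep=1$. This preserves the analytic types of
the germs and the line bundles in the corresponding sequence (\ref{ext}). It changes a local
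splitting at $p_i$ by $\beta_i$ or by $du_i/u_i$. This is an arbitrary germ of section of a
line bundle $H$, with $H=\OO(3)$ if $\ep=0$ and $H=\Omega^1_F$ if $\ep=1$.

The extension class lies in $H^1(H(R))$ for a divisor $R$ supported on the $p_i$. Let $R_+$ be
the positive part of $R$. Our modifications add to the class an arbitrary element of the
kernel of $H^1(H(R))\to H^1(H(R_+))$. Since $h^1(H(R_+))\leq h^1(H)$, we obtain all the
classes if $\ep=0$, and at least an affine hyperplane of classes if $\ep=1$.

Recall that the extensions of $\OO(c+r+2)$ by $\OO(c)$, $r\geq0$, are classified by
$H^0(\OO(r))^*$. The unbalanced ones are those killed by a nonzero section of
$\OO(\lfloor r/2\rfloor)$. Their set is $\{0\}$ if $r\leq1$. If $r\geq2$, it is the cone over
a proper secant variety of the rational normal curve, which is irreducible and spans the
space. So for $r\geq1$ it contains no affine hyperplane. There are four cases.
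\begin{itemize}
\item If $b\geq a+4$, we take $\ep=0$. A general modification is balanced.
\item If $a<b<a+4$, we take $\ep=1$. The two degrees in (\ref{ext}) differ by at most one, so
$E_1|_F$ is balanced.
\item If $b<a$, we take $\ep=1$. Here $r=a-b\geq1$, so some modification is balanced.
\item If $b=a$, we take $\ep=1$, and $E_1|_F$ is already balanced. Otherwise
$E_1|_F=\OO(-a)\oplus\OO(2-a)$, and $a\geq2$ since $d\neq0$. As $H^1(x^{a-1}E_1)=0$, a
nonzero section of $E_1|_F(a-2)$ lifts to a field of $\Der(C)$ of order $a-1$. Its initial
part has a nonzero image in $T_F$, so it is not radial. Since $m=2a$, this contradicts lemma
\ref{order}.
\end{itemize}
This proves the first assertion for all classes.

For the second one, let $D$ be a $\tau$-minimal germ and $\gamma(s)$ a parametrized smooth
curve which is not a branch of $D$. Let $b(D,\gamma)$ be the least $j$ such that
$s^j\gamma'\in\gamma^*\Der(D)$. We claim that
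$$2\,b(D,\gamma)\leq D\cdot\gamma+1 .$$
If $D$ is empty then $b(D,\gamma)=0$, and if $D$ is smooth or a node then $b(D,\gamma)\leq1$.
Otherwise we blow up $D$, with its own integers $\ep,d,k'$. Let $\tilde\gamma$ be the lift of
$\gamma$ and $D'$ the germ of $D^\ep$ at $\tilde\gamma(0)$. By (\ref{bal}),
$b(D,\gamma)\leq k'+b(D',\tilde\gamma)$. On the other hand
$D\cdot\gamma=d+1+D'\cdot\tilde\gamma$ and $2k'\leq d+1$. The claim follows by induction.

Applied to $\wC_i$ and $F$, the claim gives $2b\leq m+n$. We took $\ep=0$ only when
$2b\geq m+4$, and then $n\geq4$.
\end{proof}

From now on we fix such an $\ep$ for each class, and we write $E=E_\ep$, $T=T_\ep$ and
$$e=2-\ep .$$
For $j\geq e$ we have $[x^jT,x^jT]\subset x^{j+1}T$, $[x^jE,x^jE]\subset x^{j+1}E$ and
$H^0(x^jT)\subset\mm^2\Theta$. If $\ep=0$, every curve of the class has $b\geq n\geq4$, so that
\begin{equation}\label{four}
H^0\bigl((E|_F\cap T_F)(1)\bigr)=0 .
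\end{equation}

We recall a result of K.~Saito \cite{S1}. A singular curve other than a node is tangent to a
field with non-nilpotent linear part if and only if it is quasi-homogeneous, that is, if and
only if $\tau$ equals the Milnor number. The two eigenvalues of such a field then have a
positive rational ratio. In particular, the $\tau$-minimal curves of a class are all
quasi-homogeneous or none is.

\begin{lemma}\label{linear}
Let $C$ run through the $\tau$-minimal curves of a singular class.
\begin{enumerate}
\item We have $\Der(C)\cap\mm^2\Theta=H^0(x^eE)$, and the codimension of this space in
$\Der(C)$ is constant.
\item If one of these curves is tangent to a field with nonzero nilpotent linear part, then
all of them are. In this case $m\leq3$, $\ep=1$, and the kernel of the linear part is the only
tangent of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\ep=1$. The equality is clear, and by (\ref{bal}) the space of linear parts is
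$H^0(E|_F)$. Suppose $\ep=0$. The equality follows from (\ref{four}). A linear part preserves
four lines, so it is scalar, and a nonzero one exists if and only if $C$ is quasi-homogeneous.

A nonzero nilpotent linear part preserves the tangent cone, which is therefore its kernel. So
$\ep=1$, and $m\leq3$ by lemma \ref{order}. If $m=2$, the hamiltonian field always has such a
linear part. If $m=3$, the linear parts form a line, which is nilpotent if and only if $C$ is
not quasi-homogeneous.
\end{proof}

\section{Quotients by unipotent groups.}

Let $S$ be a variety, not necessarily irreducible. An \emph{$S$-group} is the exponential of a
vector bundle of nilpotent Lie algebras on $S$. We call an action of an $S$-group $\Gamma$ on
an $S$-variety $W$ \emph{regular} if the dimension of the orbits is locally constant.

For a regular action, the Lie algebras of the stabilizers form a vector bundle. So the
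stabilizers form a smooth group scheme, and the orbits define a smooth equivalence relation.
By Artin's theorem \cite[Cor.~6.3]{Ar}, the quotient $W/\Gamma$ exists as an algebraic space,
possibly not separated. The map $W\to W/\Gamma$ is a smooth surjection whose fibres are the
orbits. Any smooth surjection with the same fibres is the quotient map: it is invariant
because $\Gamma$ has connected fibres, and the induced map on $W/\Gamma$ is \'etale and
bijective. Quotients commute with smooth base change and with restriction to invariant locally
closed subvarieties.

Being affine, or quasi-affine, is a property of morphisms which is stable under composition
and can be checked after a smooth surjective base change. An algebraic space which is
quasi-affine over a quasi-affine variety is a quasi-affine scheme. We shall combine these
facts with the following statement, a variant of a criterion of Greuel and Pfister \cite{GrP}.

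\begin{prop}\label{step}
Let $\Gamma'\subset\Gamma$ be $S$-groups acting regularly on $W$. Let $N$ be a vector bundle
on $S$ and $g:N\to\Gamma$ a morphism such that the product map $\Gamma'\times_SN\to\Gamma$ is
smooth and surjective. Suppose that there is a subbundle $N'$ of $N\times_SW$ such that
$g(\nu)w$ and $g(\nu')w$ lie in the same $\Gamma'$-orbit if and only if $\nu-\nu'\in N'_w$.
Then $W/\Gamma'\to W/\Gamma$ is affine.
\end{prop}

\begin{proof}
Let $Q$ be the pull-back of $W/\Gamma'$ by $W\to W/\Gamma$. The map $\Gamma\times_SW\to Q$ is
smooth and surjective. Hence so is the map $N\times_SW\to Q$ which sends $(\nu,w)$ to
$([g(\nu)w],w)$. Its fibres are the cosets of $N'$. So $Q$ is the vector bundle
$(N\times_SW)/N'$, which is affine over $W$.
\end{proof}

\begin{coro}\label{abelian}
Let $\Gamma'\subset\Gamma$ be $S$-groups acting regularly on $W$.
\begin{enumerate}
\item If their orbits have the same dimension, then $W/\Gamma'=W/\Gamma$.
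\item If $[\Lie\Gamma,\Lie\Gamma]\subset\Lie\Gamma'$, then $W/\Gamma'\to W/\Gamma$ is affine.
\end{enumerate}
\end{coro}

\begin{proof}
In the first case the $\Gamma'$-orbits are open in the $\Gamma$-orbits, which are irreducible.
In the second case take $N=\Lie\Gamma$ and $g=\exp$, and let $N'_w$ be the sum of
$\Lie\Gamma'$ and of the Lie algebra of the stabilizer of $w$.
\end{proof}

\section{The moduli space of arcs relative to a curve.}

Let $G$ be the group of germs of biholomorphisms tangent to the identity. For a line $\ell$,
let $U_\ell\supset G$ be the group of those whose linear part is unipotent and preserves
$\ell$.

An \emph{arc} relative to a curve $D$ is an immersion $\gamma:(\C,0)\to(\C^2,0)$, with
parameter $s$. If its image is a branch of $D$, we add to the data a nowhere vanishing section
of the normal bundle of this branch. The \emph{type} of $\gamma$ is the list of its
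intersection numbers, finite or not, with the branches of $D$.

\begin{theorem}\label{arcs}
Let $(D_\sigma)_{\sigma\in S}$ be an algebraic family of $\tau$-minimal curves in a singular
class. Let $U$ be $G$ or $U_\ell$. In the second case, assume that the set of branches tangent
to $\ell$ does not depend on $\sigma$. Let $A_\sigma$ be the stabilizer of $D_\sigma$ in $U$,
and let $P\to S$ be the space of arcs of a given type. Then $A$ acts regularly on $P$, and
$P/A\to S$ is quasi-affine.
\end{theorem}

A field $\delta\in\Der(D)$ gives an infinitesimal deformation $\gamma^*\delta$ of an arc. It
lies in $\gamma^*\Theta$, or in $\gamma^*\Der(D_1)$ if the image of $\gamma$ is a branch
$D_1$. Indeed, if $D_1=\{x=0\}$ and the arc is $(t(s),u(s)\partial_x)$, then
$g_1x\partial_x+g_2\partial_t$ moves $\log u$ by $g_1(0,t(s))$ and $t$ by $g_2(0,t(s))$. In
both cases
$$\Lambda=\gamma^*\Der(D)\simeq\Der(D)\otimes\C[[s]]$$
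is a lattice of rank two. By Saito's determinant criterion, its colength is the sum of the
finite intersection numbers of $\gamma$.

Since $\tau$ is constant, the modules $\Der(D_\sigma)$ form a locally free family. The Lie
algebra $\fa$ of $A$ contains $\mm\Der(D)$, and by lemma \ref{linear} it has constant
codimension in $\Der(D)$. So $A$ is an $S$-group. It acts regularly, because
$\Der(D)/\mm\Der(D)=\Lambda/s\Lambda$. Moreover
\begin{equation}\label{comm}
[\fa,\fa]\subset\mm\Der(D),\qquad[\mm\Der(D),\mm\Der(D)]\subset\mm^2\Der(D).
\end{equation}
The first inclusion holds because $\fa/\mm\Der(D)$ is a nilpotent Lie algebra of dimension at
most two. We write $P/\fb$ for the quotient of $P$ by $\exp\fb$.

\begin{lemma}\label{nc}
Let $D$ be a family of normal crossing germs and $P$ an open set of arcs of a given type. Let
$\exp\fb$ be an $S$-group of automorphisms of $D$ which preserves $P$. If there is $i\geq1$
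such that $\gamma^*\fb=s^i\Lambda$ for all $\gamma\in P$, then $P/\fb\to S$ is quasi-affine.
\end{lemma}

\begin{proof}
Locally on $S$, choose coordinates $z_1,z_2$ in which $D$ is a union of axes. We describe an
arc by two series, one for each $z_j$. If $\{z_j=0\}$ is not a branch, we take
$z_j\circ\gamma$. If it is a branch which meets $\gamma$ with finite multiplicity $q$, we take
the unit $s^{-q}z_j\circ\gamma$. If it is the image of $\gamma$, we take the coordinate of the
normal section. In these coordinates $\Lambda=\C[[s]]^2$. So the orbits are the fibres of the
truncation modulo $s^i$, and $P/\fb$ is locally closed in $S\times\C^{2i}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{arcs}]
For a node we have $\fa=\mm\Der(D)$, and lemma \ref{nc} applies. We go on by induction.

Suppose first that $A$ moves the direction of the arcs. By lemma \ref{linear}, it then acts
transitively on the directions other than $\ell$. So $P/A=P_0/(A\cap G)$, where $P_0$ consists
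of the arcs with one fixed direction, and it suffices to treat $U=G$.

We may thus assume that $A$ fixes the direction of each arc. If this direction is not tangent
to $D$, we replace $S$ by the variety of pairs formed by $\sigma$ and a direction transverse
to $D_\sigma$. This variety is affine over $S$. In all cases the direction is now a section
$p'$ of the exceptional divisor $F$.

Let $D'$ be the germ of $D^\ep$ at $p'$. It is $\tau$-minimal by theorem \ref{criterion}.
Lifting identifies $P$ with the set of arcs relative to $D'$ which have a given type and are
transverse to $F$; a normal section is multiplied by $s$ in the process. Let $\mm'$ be the
maximal ideal at $p'$ and $\Lambda'$ the lattice of the lifted arc. Let $\fa'$ be the Lie
algebra of the stabilizer of $D'$ in $U_{\ell'}$, where $\ell'$ is the tangent to $F$ at $p'$.
It contains $\fa$, and its group preserves $P$. If $D'$ is singular, $P/\fa'\to S$ is
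quasi-affine by induction.

\smallskip
\emph{First case: $\fa\not\subset\mm^2\Theta$.} By lemma \ref{linear}, $\ep=1$, $k'\leq1$ and
$D'$ is singular. By (\ref{bal}), $H^0(xE)\subset\fa$ generates $xE$, so
$\gamma^*\fa\supset s\Lambda'$. Put $\fb=\fa+\mm'\Der(D')$. Then $\gamma^*\fb=\gamma^*\fa$, so
$\fb$ has constant codimension in $\Der(D')$ and $P/\fa=P/\fb$. By (\ref{comm}) and corollary
\ref{abelian}, $P/\fb\to P/\fa'$ is affine.

\smallskip
\emph{Second case: $\fa=H^0(x^eE)$.} We first check that $P/x^e\Der(D')\to S$ is
quasi-affine. If $D'$ has normal crossings, this is lemma \ref{nc}. Otherwise we apply
(\ref{comm}) and corollary \ref{abelian} to the chain
$\fa'\supset\mm'\Der(D')\supset\mm'^2\Der(D')$. This suffices, since $\mm'^e\Der(D')$ and
$x^e\Der(D')$ both give the tangent space $s^e\Lambda'$.

Put $r=\max(e,k)$. By (\ref{bal}) we have $\fa=H^0(x^rE)$ and
$\gamma^*\fa\supset s^{r+1}\Lambda'$. As in the first case, $\fb=\fa+\mm'x^r\Der(D')$ has
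constant codimension and $P/\fa=P/\fb$. In the chain
$$x^e\Der(D')\supset x^{e+1}\Der(D')\supset\dots\supset x^r\Der(D')\supset\fb,$$
each term acts regularly and contains the derived algebra of the preceding one. Corollary
\ref{abelian} ends the proof.
\end{proof}

\section{The quotient by the unipotent biholomorphisms.}

We now reach the main step.

\begin{theorem}\label{unipotent}
Let $\TT$ be any topological class and $\ell$ a line. Let $W$ be the variety of the curves of
$\TT_{\min}$ whose set of branches tangent to $\ell$ is a given one, possibly empty. Then
$W/G$ and $W/U_\ell$ are smooth quasi-affine varieties.
\end{theorem}

For a normal crossing curve, $W/G$ is the space of positions of the tangents, and $W/U_\ell$
is a point or $\C^*$. For the other classes, both actions are regular by lemma \ref{linear},
and the quotients are smooth because $W$ is. We assume the theorem for the germs of $C^\ep$.

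Let $\Pi$ be the variety of positions of $(p_1,\dots,p_n)$. It is quasi-affine, since each
$p_i$ is either fixed or varies in the affine line $F\setminus\{\ell\}$. We center the
coordinates $(x,t)$ at $p_i$. Let $W_i$ and $U_i$ be the variety and the group which the
theorem attaches to the class of $(C^\ep,p_i)$ and to the tangent line of $F$. By induction,
$$B=\Pi\times\prod_iW_i/U_i$$
is a smooth quasi-affine variety.

Let $W^\sharp\supset W$ be the set of curves of $\TT$, in the same position with respect to
$\ell$, for which the germs of $C^\ep$ are $\tau$-minimal. It maps to $B$. By theorem
\ref{criterion}, $W$ is the open subset of $W^\sharp$ where $E|_F$ is balanced.

For $j\geq e$, let $K_j=\prod_i\exp(x^jT_{p_i})$. If $\ep=0$, let $K_1$ be the product of the
subgroups of the $U_i$ which fix $F$ pointwise. These are $\Pi$-groups. They act on $W^\sharp$
by moving each germ $\wC_i$ separately. The actions are regular, because $\tau(C^\ep)$ is
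constant and $T/(E+x^jT)$ has length $jm$. Each $K_j$ is normal in $K_1$, and lifting gives
$G\subset K_1$. The group $K_e$ acts trivially on $T|_F$, so it preserves $W$.

\begin{lemma}\label{zero}
The morphism $W^\sharp/K_1\to B$ is quasi-affine.
\end{lemma}

\begin{proof}
We make the smooth surjective base change $S=\Pi\times\prod W_i\to B$, and denote by $D_i$ the
tautological families on $S$. Consider the data of a curve $C\in W^\sharp$, a point
$\sigma\in S$ with the same image in $\Pi$, and elements $\varphi_i\in U_i$ sending
$(C^\ep,p_i)$ to $D_{i,\sigma}$. These data are determined by $\sigma$ and the $\varphi_i$.
Their space maps smoothly onto $(W^\sharp/K_1)\times_BS$. The fibres are the double cosets
under the stabilizers $A_i$ of the $D_i$ on the left and under $K_1$ on the right.

The class of $\varphi_i$ modulo $K_1$ is the arc $\varphi_i|_F$, endowed with the normal
section $d\varphi_i(\partial_x)$ if $\ep=1$. By (T2), the only conditions on this arc are its
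type and the initial terms imposed by $\varphi_i\in U_i$. Let $P_i$ be the space of such arcs.
We get
$$(W^\sharp/K_1)\times_BS=P_1/A_1\times_S\dots\times_SP_n/A_n .$$
If $D_i$ is singular, $P_i/A_i\to S$ is quasi-affine by theorem \ref{arcs}. If $D_i$ is
smooth and transverse to $F$, then $P_i/A_i=S$. If it is smooth and tangent to $F$, then
$P_i/A_i=S\times\C^*$: the invariant is the leading coefficient, along the arc, of the
Weierstrass equation of $D_i$.
\end{proof}

\begin{lemma}\label{one}
If $\ep=0$, then $GK_2$ acts regularly on $W^\sharp$, and $W^\sharp/GK_2\to W^\sharp/K_1$ is
affine.
\end{lemma}

\begin{proof}
Let $N$ be the space of families $\nu$ of germs of sections of $T|_F$ at the $p_i$ whose
values at the $p_i$ are tangent to $F$. The map $\nu\mapsto\varphi_\nu=\mathrm{id}+x\nu(t)$
identifies the varieties $N$ and $K_1/K_2$. If $\nu_x$ is the component of $\nu$ on
$\partial_x$, the group law is
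$$\varphi_\eta\circ\varphi_\nu\equiv\varphi_{\nu+(1+\nu_x)\eta}\pmod{K_2}.$$

Fix $C\in W^\sharp$. The space $N_C=N\cap E|_F$ is a module over the functions of $t$, so it
is a connected subgroup for this law. It has the same Lie algebra as the image of the
stabilizer of $C$, hence it is this image. The image of $G$ is $N_G=H^0(T_F(1))$, whose
elements have no component on $\partial_x$.

Therefore $\varphi_\nu^{-1}(C)$ and $\varphi_{\nu'}^{-1}(C)$ are equivalent under $GK_2$ if
and only if $\nu'$ lies in the double coset of $\nu$, which is $\nu+N_C+N_G$. The sum
$N_C+N_G$ is direct by (\ref{four}). The codimension of $N_C$ is constant. Indeed $E|_F$ has
colength $m$ in $T|_F$, and its germ at $p_i$ lies in $N$ unless $\wC_i$ is smooth and
transverse to $F$. So the action is regular, and proposition \ref{step} applies with
$g(\nu)=\varphi_\nu^{-1}$.
\end{proof}

\begin{lemma}\label{higher}
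For $j\geq e$, the group $GK_j$ acts regularly on $W$, and $W/GK_{j+1}\to W/GK_j$ is affine,
with fibre $H^1(E|_F(j))$. If moreover $j\geq k$, then $W/GK_j=W/G$.
\end{lemma}

\begin{proof}
Let $C\in W$. A field $\xi\in\mm^2\Theta$ is tangent to the $K_j$-orbit of $C$ if and only if
it lies in $E+x^jT$. It then defines a section of $E/x^jE$. By (\ref{bal}) and lemma
\ref{linear}, such fields form the space $H^0(x^eE)+H^0(x^jT)$. Its codimension is constant
because the splitting type of $E|_F$ is constant. So $GK_j$ acts regularly. Since subgroups of
a unipotent group are connected, we also obtain that the stabilizer in $G$ of the $K_j$-orbit
of $C$ is the product of $\exp H^0(x^jT)$ and of the stabilizer of $C$.

Let $\nu,\nu'\in\Lie K_j$. We apply the last statement to the curve $\exp(\nu)C\in W$. It
shows that $\exp(\nu)C$ and $\exp(\nu')C$ are equivalent under $GK_{j+1}$ if and only if they
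are equivalent under $\exp H^0(x^jT)\cdot K_{j+1}$. As $K_j/K_{j+1}$ is abelian, this means
that
$$\nu-\nu'\in H^0(x^jT)+\bigoplus_i\bigl(x^jE+x^{j+1}T\bigr)_{p_i}.$$
The quotient of $\Lie K_j$ by this subspace is $H^1(E|_F(j))$, whose dimension is constant.
So proposition \ref{step} applies.

If $j\geq k$, then $H^1(x^jE)=0$, so $H^0(x^jT)$ maps onto $H^0(x^jT/x^jE)$. The orbits of $G$
and $GK_j$ then have the same dimension.
\end{proof}

If $\ep=1$ we have $GK_1=K_1$. So in both cases the three lemmas show that $W/G\to B$ is
quasi-affine. This proves theorem \ref{unipotent} for $G$.

\bigskip
It remains to divide by $U_\ell/G\simeq\C$. If some branch is not tangent to $\ell$, we can
normalize its tangent, and $W/U_\ell$ is a closed subvariety of $W/G$.

Assume now that $\ell=\{y=0\}$ is the only tangent. Then $\ep=1$ and $n=1$. The germ
$D=\wC\cup F$ is not a node, since $\wC\cdot F=m\geq2$. In the chart $y=tx$, put
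$$\fh_j=t^j\,\C[[t]]\,t\partial_t\oplus t^j\,\C[[t]]\,x\partial_x .$$
These are Lie algebras, and $[\fh_1,\fh_1]\subset\fh_2$. The lattice $\Lambda=\Der(D)|_F$ has
colength $m-1$ in $\fh_0$. It lies in $\fh_1$ unless $D$ is quasi-homogeneous. The generator
$y\partial_x$ of $U_\ell/G$ lifts to
$$v=t\,(x\partial_x-t\partial_t)\in\fh_1 .$$
Let $\fl$ be the image of $\Lambda\cap\fh_1$ in the plane $\fh_1/\fh_2$. We denote by
$(\alpha,\beta)$ the class of $t(\alpha t\partial_t+\beta x\partial_x)$, so that $v$ has class
$(-1,1)$. A free action of $\C$ may have a non-separated quotient. The following lemma is what
excludes this here.

\begin{lemma}\label{slope}
Let $D$ be $\tau$-minimal. Suppose that $m\geq5$, or that $m\geq3$ and $D$ is
quasi-homogeneous. If $(1,\beta)\in\fl$, then $\beta\in\Q_{>0}$.
\end{lemma}

\begin{proof}
If $D$ is quasi-homogeneous, $\Lambda$ contains an element $\eta$ congruent to
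$t\partial_t+c\,x\partial_x$ modulo $\fh_1$, with $c\in\Q_{>0}$. Then $\Lambda$ is generated
by $\eta$ and $t^{m-1}x\partial_x$. For $m\geq3$, it follows that $\fl$ is spanned by $(1,c)$.

In general, suppose $\beta\notin\Q_{>0}$. We show that $m\leq4$. There is a field
$$\delta=\bigl(t^2+O(t^3)+x\,g(x,t)\bigr)\partial_t+\bigl(\beta t+O(t^2)+O(x)\bigr)\,x\partial_x$$
tangent to $D$. On a branch of $\wC$, let $q$ and $r$ be the orders of $x$ and $t$. Suppose
$q>r$. The relation $\delta(t)\,dx=\delta(x)\,dt$ gives, on this branch,
$$x\,g=(\beta r/q-1)\,t^2+\text{terms of higher order}.$$
So $xg$ has order $2r$, which forces $g(0)\neq0$ and $q=2r$.

If $g(0)=0$, all the branches of $\wC$ are therefore transverse to $F$, and $D$ has
multiplicity $m+1$. The field $\delta$ has order two, and its initial part is not radial since
$\beta\neq1$. Lemma \ref{order} gives $m+1\leq5$.

If $g(0)\neq0$, the initial part of $\delta$ is $g(0)x\partial_t$. By lemma \ref{order}, $D$
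has multiplicity at most three, so $\wC$ has multiplicity at most two. As $q\leq2\min(q,r)$ on
each branch, we get $m\leq4$ again.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{unipotent}]
Suppose that $m=2$, or that $m=3$ and $D$ is not quasi-homogeneous. Counting colengths, we get
$\Lambda\supset\fh_1$, so $v\in H^0(E|_F)$. By (\ref{bal}), $v$ lifts to a field tangent to
$C$ with linear part $y\partial_x$. Hence $W/U_\ell=W/G$.

In the other cases we use the base change $S\to B$ of lemma \ref{zero}. The map $W\to B$ is
$U_\ell$-invariant, because $U_\ell$ lifts into $U_1$. By a family of elements of $U_1$ we
straighten the distinguished branch of $D_\sigma$ to $F$. We claim that, on an open subset of
$S$ containing the image of $W\times_BS$, there is an algebraic family of linear forms
$\chi_\sigma$ on $\fh_1/\fh_2$ with
$$\chi_\sigma(\fl_\sigma)=0,\qquad\chi_\sigma(v)=1 .$$

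Suppose that $m=4$ and that $D$ is not quasi-homogeneous. Then $\Lambda$ has colength one in
$\fh_1$. So it contains $\fh_2$, and the $\fl_\sigma$ form a line bundle. For a curve of $W$
we have $E|_F=\OO(-1)^2$, hence $v\notin\Lambda$ and $(-1,1)\notin\fl$. The line $\fl$ is
unchanged by conjugation under $\exp\fh_1$, and the claim follows in this case.

In the remaining cases, lemma \ref{slope} shows that each $\fl_\sigma$ lies in the line
$\alpha=0$ or in a line $\beta=c\alpha$ with $c\in\Q_{>0}$. These are countably many closed
conditions on $\sigma$, and $S$ is irreducible. So one of these lines contains all the
$\fl_\sigma$. It does not contain $(-1,1)$, which proves the claim.

The space $P_1$ of lemma \ref{zero} is now $S\times\exp\fh_1$. The group $A_1$ acts on the
left through $\exp(\Lambda\cap\fh_1)$, and $U_\ell/G$ acts on the right through $\exp(\C v)$.
The form $\chi_\sigma$ integrates to an additive character of $\exp\fh_1$ which is trivial on
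$\exp(\Lambda\cap\fh_1)$. It thus defines a function $\chi$ on $(W/G)\times_BS$, and the
action of $U_\ell/G$ translates the values of $\chi$ simply transitively. So
$(W/U_\ell)\times_BS$ is the closed subvariety $\{\chi=0\}$ of $(W/G)\times_BS$. Hence
$W/U_\ell\to B$ is quasi-affine.
\end{proof}

\section{The generic component of the moduli space.}

\begin{theorem}\label{main}
For every topological class $\TT$, the action of the germs of biholomorphisms on $\TT_{\min}$
has a geometric quotient $M$. It is an irreducible quasi-projective variety with abelian
quotient singularities, and it is rational.
\end{theorem}

For normal crossings $M$ is a point, and we leave this case aside. Let $\TT_0\subset\TT$
consist of the curves whose first three distinct tangents, as far as they exist, are
$\ell=\{y=0\}$, $\{x=0\}$ and $\{y=x\}$. Let $W_0=\TT_0\cap\TT_{\min}$. The variety
$\TT_{\min}$ is a homogeneous bundle with fibre $W_0$ over the space of these lines. So it
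suffices to divide $W_0$ by the stabilizer $U\rtimes\mathbb T$ of the lines. Here $U=U_\ell$
if there is one tangent, and $U=G$ otherwise. The torus $\mathbb T$ consists of the
homotheties if there are at least three tangents, and of the diagonal matrices otherwise.

By theorem \ref{unipotent}, $Q=W_0/U$ is a smooth quasi-affine variety. The torus acts on it
with orbits of constant dimension. The nowhere vanishing regular functions on $W_0$ are
$U$-invariant and are eigenfunctions of $\mathbb T$, because these groups are connected and
$U$ has no multiplicative character. Let $\mathbb T'$ be the common kernel of their weights.

\begin{lemma}\label{limit}
If $\mathbb T'$ is infinite, its identity component is a one-parameter group $\lambda$ with
the following property. Every curve of $\TT_0$ is $U$-equivalent to a curve $C$ such that
$\lambda(c)^{-1}(C)$ has a limit in $\TT_0$ as $c\to0$.
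\end{lemma}

\begin{proof}
For each tangent $L$, choose coordinates $(x_L,y_L)$ of the form $(x,y-t_Lx)$ or $(y,x)$ with
$L=\{y_L=0\}$. Consider all the Puiseux series $y_L=\sum_{\rho>1}c_\rho x_L^\rho$ of the
branches tangent to $L$, conjugates included. We call $(L,\rho)$ a \emph{splitting} if two of
these series first differ at the exponent $\rho$. The product of the $c_\rho-c'_\rho$ over all
such ordered pairs is a nowhere vanishing regular function on $\TT_0$. Its weight is a nonzero
multiple of $\mathrm{wt}(y_L)-\rho\,\mathrm{wt}(x_L)$.

Suppose that there are at least three tangents. This weight is then nonzero, so there is no
splitting. The branches are smooth and transverse, and we take for $\lambda$ the homotheties.
The limit is the tangent cone.

Suppose that there are at most two tangents. Two different splittings have independent
weights. There is at least one splitting, since the curves do not have normal crossings. So
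there is exactly one, say $(\{y=0\},\rho)$ after exchanging $x$ and $y$ if necessary. The
terms of exponent less than $\rho$ are common to all the series tangent to $\{y=0\}$, and they
form a polynomial. A second tangent, if there is one, carries a single smooth branch. An
element of $G$ removes the polynomial and sends that branch to $\{x=0\}$. The series become
$y=c_\rho x^\rho+\cdots$ with pairwise distinct $c_\rho$. We take
$\lambda(c)=(c^px,c^qy)$, with $p,q$ positive and coprime and $q/p=\rho$. The limit is the
curve $\prod(y-c_\rho x^\rho)=0$, together with $\{x=0\}$ if there are two tangents. It
belongs to $\TT_0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Choose nowhere vanishing functions whose weights form a basis of the character group of
$\mathbb T/\mathbb T'$. Let $Q'\subset Q$ be the subvariety where they are all equal to $1$.
Then $Q=\mathbb T\times^{\mathbb T'}Q'$, and we have to divide $Q'$ by $\mathbb T'$. A finite
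quotient of a quasi-projective variety is quasi-projective. So we only have to divide by the
group $\lambda$ of lemma \ref{limit}, when it exists.

Say that a function $g$ has degree $j$ if $g(\lambda(c)^{-1}C)=c^jg(C)$. By lemma \ref{limit},
the $U$-invariant regular functions on $\TT_0$ only have nonnegative degrees. The divisor
class group of $\TT_0$ is trivial. So any regular function on $W_0$ extends to $\TT_0$ after
multiplication by a nowhere vanishing function on $W_0$, and such a function has degree zero.
Hence the algebra of regular functions on $Q$ is nonnegatively graded.

Choose a finitely generated graded subalgebra $R$ such that $Q$ is open in
$\operatorname{Spec}R$. As the orbits have constant dimension, $\lambda$ acts on $Q'$ either
trivially or without fixed points. In the second case, $Q'/\lambda$ exists as a locally closed
subvariety of $\operatorname{Proj}R$. Thus $M=Q/\mathbb T$ is a geometric quotient and is
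quasi-projective. It is irreducible by (T1). Since $Q$ is smooth, the slice theorem shows that
$M$ is locally the quotient of a smooth germ by a finite abelian group.

\smallskip
We turn to rationality. Let $\TT_1\subset\TT$ consist of the curves whose first tangent is
$\ell$, and let $G_\ell$ be the group of germs of biholomorphisms whose linear part preserves
$\ell$. Let $V_h$ be the variety of the possible clusters of infinitely near points of these
curves, up to height $h$. For $h$ large, two curves with the same cluster are equivalent. This
is finite determinacy, in the form of \cite[Prop.~1.2]{GP}. So the equivariant surjection
$\TT_1\to V_h$ gives $\C(M)=\C(V_h)^{G_\ell}$.

We build $V_h$ by adding one point at a time. A new point is either determined by the
preceding ones, or varies in an open subset of an exceptional curve. Each exceptional curve
carries a distinguished point: it is $\ell$ on the first one, and the intersection with the
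preceding exceptional curve on the others. Its complement is an affine line, and $G_\ell$ acts
by affine maps between these lines. We obtain a tower of $G_\ell$-stable fields
$$\C=L_0\subset L_1\subset\dots\subset L_r=\C(V_h),\qquad L_{i+1}=L_i(t_i),$$
in which each polynomial ring $L_i[t_i]$ is stable.

Miyata's lemma \cite{Mi} states that if a group acts on a polynomial ring $L[t]$ by ring
automorphisms preserving the field $L$, then the invariant field of $L(t)$ is generated over
that of $L$ by one invariant polynomial. So at each step the invariant field is unchanged or
acquires one transcendental generator. Hence $\C(M)$ is purely transcendental over $\C$.
\end{proof}

\bigskip
\noindent\textbf{Examples.} Consider the class studied in \cite{Gr,GP}, with $p\geq5$ smooth
transverse branches
$$y=t_ix+c_ix^2+\cdots,\qquad i=1,\dots,p .$$
Here $a=0$, $b=p$ and $\ep=0$. Up to a nonzero factor, the class of the second extension
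(\ref{ext}) has the coordinates
$$\kappa_j=\sum_{i=1}^p\frac{c_i\,t_i^{\,j}}{\prod_{i'\neq i}(t_i-t_{i'})},\qquad
0\leq j\leq p-5 .$$
By theorem \ref{criterion}, the curve is $\tau$-minimal if and only if the Hankel matrix
$$(\kappa_{i+j}),\qquad 0\leq i\leq\lfloor(p-5)/2\rfloor,\quad 0\leq j\leq\lceil(p-5)/2\rceil,$$
has maximal rank. This condition only involves the tangents and the curvatures of the
branches.

By lemmas \ref{one} and \ref{higher}, $Q$ maps onto the variety of pairs formed by the
cross-ratios and a vector $\kappa$ of maximal rank. This map is a tower of fibrations in
affine spaces of dimensions $p-7,\ p-9,\dots$. Dividing by the homotheties, we recover
Granger's dimension $(p-3)+(p-5)+(p-7)+\cdots$.

For six branches, $M$ is the product of the space of cross-ratios with the projective line
$(a_{2,2}:a_{2,3})$, in the notation of \cite{GP}. The generic normal form of that paper
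covers the chart $a_{2,2}\neq0$. For nine branches, $M$ has dimension $12$, and it classifies
exactly the curves for which
$$\det\begin{pmatrix}\kappa_0&\kappa_1&\kappa_2\\ \kappa_1&\kappa_2&\kappa_3\\
\kappa_2&\kappa_3&\kappa_4\end{pmatrix}\neq0 .$$

\end{document}
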